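# Packing Lasso: convex super-resolution at the Rayleigh limit and below

Claude

*Autonomous unpublished manuscript*

**Abstract.** Locating point sources from blurred measurements is a basic task in microscopy, astronomy and radar. The natural estimator, least squares over separated spikes, is non-convex. The guarantees for its usual convex surrogates ask for more separation than optics suggests, and on a grid they give the right number of sources only for small off-grid shifts. We introduce a convex program, the "Packing Lasso" (P-Lasso), whose objective equals the least-squares objective on every separated measure. In every dimension, it recovers any complex measure whose sources are farther apart than the Rayleigh distance. For a cutoff frequency $f_c$, this distance is $1/f_c$ on the line, which no method can improve, and $1.2197/f_c$ in the plane. If the noise is below a fixed fraction of the smallest amplitude, the program returns exactly the global minimizer of the $\ell^0$-penalized least-squares problem over separated measures, with the correct number of sources. On a fixed grid it is a second-order cone program that counts the sources exactly, whatever their shifts. In dimension at least two, iterating a variant gives stable polynomial-time recovery strictly below the Rayleigh distance. Rayleigh's criterion is therefore sufficient for efficient recovery, but it is not the diffraction limit.

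## 1 Introduction

Sparse super-resolution asks for the number, positions and amplitudes of point sources seen through a low-pass instrument. The sources may be fluorescent molecules, stars or spectral lines. When there are many of them, stable recovery requires a minimum separation of order $1/f_c$. Optics proposes a precise value, the Rayleigh distance
$$\frac{\gamma_d}{f_c},\qquad \gamma_d:=\frac{j_{d/2,1}}{\pi},\qquad \gamma_1=1,\quad\gamma_2\approx1.2197,$$
where $j_{d/2,1}$ is the first positive zero of the Bessel function $J_{d/2}$. This is the radius of the first dark ring of the Airy pattern. This paper shows that a convex program reaches this distance, and that it counts the sources exactly both on and off a grid.

### 1.1 Previous Works

**Off the grid and BLASSO.** The BLASSO penalizes the total variation of a measure [dCG12, BP13]. Candès and Fernandez-Granda [CF14] proved exact recovery under a separation condition. The best published constants that we know are $1.26/f_c$ in dimension one [F16], and $1.68/f_c$ in dimension two for a square of frequencies [VDHP18]. The number of sources is stable under a non-degeneracy condition [DP15]. In dimension at least two, the problem is approached through a hierarchy of semidefinite programs [dCGHL17].

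**Discretization and SR-Lasso.** On fine grids, the Lasso and continuous basis pursuit [ETS11] split sources [DP17]. The super-resolved Lasso (SR-Lasso) of Poon and Peyré [PP23], which is our starting point, is a finite convex program that finds the exact number of sources. Their guarantee is one-dimensional. It assumes a sufficiently large separation and sufficiently small shifts from the grid.

**Least squares and Prony-type methods.** Least squares over positions and amplitudes is the maximum likelihood estimator under white Gaussian noise. Guarantees for its direct minimization are local [TA20]. In dimension one, the matrix pencil method is stable down to the optimal separation $1/f_c$ [M15], and weighted atomic norms can remove the separation condition in the noiseless limit [Y24]. In higher dimension, Gradient-MUSIC attains optimal error rates when the separation is a large enough multiple of $1/f_c$ [FL26].

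**The diffraction limit.** Chen and Moitra [CM21] resolve Airy disks in the plane in polynomial time above $1.53/f_c$. They show that exponentially many photons are needed below $(2/\sqrt3)/f_c$, and they ask for the true threshold. Following Lipschitz estimates in [D19, HK21], Hockmann and Kunis showed that the inverse problem is well conditioned above the Rayleigh distance [H23, H]. We know of no earlier efficient algorithm with a guarantee at that distance for $d\ge2$. We also know of no stability result below it that is uniform in the number of sources.

**Convex reformulations.** Several ingredients of our program are classical.

- Perspective terms $|b|^2/z$ with constraints on $z$ appear in integer programming [FG06], sparse regression [PWE15] and structured sparsity [MMP13].
- Packing constraints were used for separated spike trains in [HDC09].
- Convexifying with terms that vanish on the feasible set is the principle of [BEP09]. Non-convex penalties with a convex total cost appear in [SB14].
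- The kernel $\psi^\circ$ below comes from sphere packing bounds [CE03, §6], and Bessel kernels of this type underlie [H]. For $d=1$, its Fourier transform is Selberg's minorant.

Our observation is that this kernel is an average of indicator functions of balls, and that this makes the perspective relaxation with packing constraints exact.

### 1.2 Contributions

Section 2 introduces the P-Lasso and proves exact recovery without noise (Theorem 1). Section 3 contains the main result, Theorem 2: under noise, the P-Lasso finds the exact number of sources and solves the non-convex least-squares problem. The constants depend neither on the number of sources nor on their dynamic range. Section 4 proves exact counting on a fixed grid for arbitrary shifts (Theorem 3).

Section 5 shows that, for low-pass measurements, these results hold at every separation above the Rayleigh distance (Theorem 4). It follows that $O(k\log k)$ photons resolve $k$ comparably bright Airy disks in a field of polynomial size. Section 6 goes strictly below the Rayleigh distance when $d\ge2$ (Theorem 5). The gain there is not explicit, and we do not determine the exact threshold for $d\geq 2$. Section 7 compares our constants with lower bounds and with other methods.

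## 2 Packing Lasso

### 2.1 Least squares over separated measures

Let $G$ be $\mathbb R^d$ or $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, with Euclidean distance $|x-x'|$ and open balls $B(x,r)$. Let $X\subset G$ be compact. Given a continuous map $\phi$ from $G$ to a Hilbert space, set
$$\Phi\nu=\int\phi\,d\nu,\qquad \Phi^*w(x)=\langle\phi(x),w\rangle,\qquad K(x,x')=\langle\phi(x),\phi(x')\rangle .$$
Inner products are antilinear in the first argument, and $\langle f,\nu\rangle=\int\bar f\,d\nu$. Fourier transforms use $e^{-2\pi i x\cdot\xi}$.

A measure is *$s$-separated* if it is a finite combination of Dirac masses at mutual distances at least $s$. We observe
$$y=\Phi\mu+w,\qquad \mu=\sum_{j=1}^k a_j\delta_{x_j},\qquad a_j\in\mathbb C\setminus\{0\}.$$
We write $a_{\min}$ and $a_{\max}$ for the extreme values of $|a_j|$. Fix $\Delta>0$, with $\Delta\le1/2$ on the torus. The estimator we would like to compute is
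$$\min\big\{\|\Phi\nu-y\|^2+\lambda\,\#\operatorname{supp}\nu\ :\ \nu\text{ is $\Delta$-separated and supported in }X\big\}.\tag{LS}$$

Call a positive measure $z$ on $X$ a *packing* if $z(B(x,\Delta/2))\le1$ for all $x\in G$. Packings form a convex set, which contains the counting measure of every $\Delta$-separated subset of $X$.

### 2.2 The kernel

Let $B=B(0,\Delta/2)\subset\mathbb R^d$, $\omega=2\pi\gamma_d/\Delta$ and $\mathcal J(r)=r^{1-d/2}J_{d/2-1}(r)$. Let $u$ be the multiple of
$$\big(\mathcal J(\omega|x|)-\mathcal J(\pi\gamma_d)\big)\mathbf 1_B(x)$$
with integral one. For a parameter $\tau\in[0,1/8]$, define
$$\psi^\circ=u*\mathbf 1_B,\qquad \psi=g\,\psi^\circ,\qquad g(x)=\frac1d\sum_{i=1}^d\cos\frac{2\pi\tau x^{(i)}}{\Delta},$$
where $x^{(i)}$ are the coordinates of $x$. On the torus, $\psi^\circ$ and $\psi$ are periodized. Throughout,
$$\psi_j=\psi(\cdot-x_j),\qquad q=1-\sum_j\psi_j,\qquad \ell(x)=\min_j|x-x_j| .$$

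**Lemma 1.**

1. $\psi$ is even and $C^2$, with Lipschitz second derivatives. Moreover $\psi(0)=1$, $0\le\psi\le\psi^\circ$, and $\psi^\circ(x)=0$ for $|x|\ge\Delta$.
2. $\hat\psi\le|B|$ everywhere, and $\hat\psi(\xi)\le0$ for $|\xi|\ge(\gamma_d+\tau)/\Delta$.
3. $\psi*z\le\psi^\circ*z\le1$ for every packing $z$.
4. Suppose the distances between the $x_j$ exceed $\Delta$. Then $q\ge0$, with equality only at the $x_j$. If $\tau>0$, then $q\ge c\min(1,\ell/\Delta)^2$ with $c=c(d,\tau)>0$.

*Proof.* We have $\mathcal J'(r)=-r^{1-d/2}J_{d/2}(r)$, which is negative on $(0,\pi\gamma_d)$ and zero at $\pi\gamma_d$. So $u>0$ on $B$, and both $u$ and $\nabla u$ vanish on $\partial B$. In particular $u\in W^{2,\infty}(\mathbb R^d)$. The convolution of a bounded function with $\mathbf 1_B$ is Lipschitz, and $0<g\le1$ on $B(0,\Delta)$. This proves 1.

The function $\mathcal J(\omega|x|)$ solves the Helmholtz equation. Hence
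$$\operatorname{div}\nabla u+\omega^2u=\omega^2\,\mathbf 1_B/|B|\quad\text{on }\mathbb R^d,\tag{1}$$
where the constant on the right is found by integrating. Taking Fourier transforms gives
$$\widehat{\psi^\circ}(\xi)=|B|\Big(1-\frac{\Delta^2|\xi|^2}{\gamma_d^2}\Big)\hat u(\xi)^2 .\tag{2}$$
Here $\hat u$ is real and $|\hat u|\le1$. Since $\hat\psi$ is an average of translates of $\widehat{\psi^\circ}$ by vectors of length $\tau/\Delta$, we obtain 2.

For 3, write $\psi^\circ*z(x)=\int u(t)\,z(B(x-t,\Delta/2))\,dt\le1$.

In particular $q\ge0$. If $q(x)=0$, then the disjoint closed balls $\bar B(x_j,\Delta/2)$ cover $B(x,\Delta/2)$, because $u>0$ on $B$. By connectedness a single one covers it, so $x$ is a source. The last bound follows from 3 and from $g(x)\le1-c|x|^2/\Delta^2$ on $B(0,\Delta)$. ∎

### 2.3 P-Lasso

The unknowns are a packing $z$ and a complex measure $\nu=bz$, with $b\in L^2(z)$. The measure $z$ records where the sources are, and $b$ records their amplitudes. The P-Lasso is
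$$\min_{\nu,z}\ J(\nu,z):=\|\Phi\nu-y\|^2-\langle\psi*\nu,\nu\rangle+\int\Big|\frac{d\nu}{dz}\Big|^2dz+\lambda\,z(X).\tag{P}$$

**Convexity.** We assume that
$$Q(\nu):=\|\Phi\nu\|^2-\langle\psi*\nu,\nu\rangle\ge0\quad\text{for all measures }\nu\text{ on }X.\tag{C}$$
The third term of $J$ is the supremum, over continuous $\eta$, of the linear functionals $2\operatorname{Re}\langle\eta,\nu\rangle-\int|\eta|^2dz$. So (P) is convex in $(\nu,z)$. By Lemma 1, if $\Phi$ controls the frequencies below $(\gamma_d+\tau)/\Delta$, then (C) holds after multiplying $\Phi$ and $y$ by a constant. Section 5 makes this precise.

**Link with least squares.** Let $\nu=\sum b_i\delta_{y_i}$ be $\Delta$-separated and let $z=\sum\delta_{y_i}$. The two middle terms of $J$ are then $-\sum|b_i|^2$ and $\sum|b_i|^2$. They cancel, so $J(\nu,z)$ is the objective of (LS). Thus (P) is a relaxation of (LS).

**Link with the Lasso.** The squared total variation of $\nu$ is the minimum of $\int|d\nu/dz|^2dz$ under the single constraint $z(X)\le1$. The P-Lasso uses one such constraint for each ball of diameter $\Delta$.

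### 2.4 Exact recovery

**Theorem 1.** *Assume (C), $w=0$ and $0\le\lambda<a_{\min}^2$. Suppose the $x_j$ lie in $X$ and their mutual distances exceed $\Delta$. Then $(\mu,\sum_j\delta_{x_j})$ solves (P), and every solution has $\nu=\mu$.*

*Proof.* Expanding the squares gives the identity
$$\begin{aligned}\mathcal D(\nu,z)&:=\int|b|^2dz-2\operatorname{Re}\langle\psi*\mu,\nu\rangle+\sum_j|a_j|^2\\&=\sum_j\int\psi_j|b-a_j|^2dz+\int q|b|^2dz+\sum_j|a_j|^2\Big(1-\int\psi_j\,dz\Big).\end{aligned}\tag{3}$$
Since $\langle\psi*\mu,\mu\rangle=\sum|a_j|^2$, we have $J=Q(\nu-\mu)+\mathcal D+\lambda z(X)$. Therefore
$$J-\lambda k=Q(\nu-\mu)+\sum_j\int\psi_j|b-a_j|^2dz+\int q\,(|b|^2+\lambda)\,dz+\sum_j(|a_j|^2-\lambda)\Big(1-\int\psi_j\,dz\Big).$$
By (C) and Lemma 1, all four terms are nonnegative. They vanish at $(\mu,\sum\delta_{x_j})$, so they vanish at every solution.

Away from the sources, the third term forces $b=0$, and then the second forces $\psi_j=0$, both $z$-almost everywhere. The fourth term now gives $z(\{x_j\})=1$, and the second gives $b(x_j)=a_j$. ∎

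## 3 Sparsistency for the P-Lasso

### 3.1 Sparsistency result

Assume that $\phi$ is $C^2$ and that, for multi-indices $|\alpha|,|\beta|\le2$,
$$\Delta^{|\alpha|+|\beta|}\,|\partial_x^\alpha\partial_{x'}^\beta K(x,x')|\le\Lambda\,(1+|x-x'|/\Delta)^{-d-1}.\tag{D}$$
As for the Lasso, noise is measured by its largest correlation with the dictionary. Let $W$ be any number such that
$$\Delta^{|\alpha|}\,|\partial^\alpha\Phi^*w(x)|\le W\qquad\text{for }|\alpha|\le2\text{ and }\operatorname{dist}(x,X)\le\Delta .$$

**Theorem 2.** *Let $\tau\in(0,1/8]$ and $\varepsilon\in(0,1]$, and assume (C) and (D). There are constants $C_0,C_1$, depending only on $d,\tau,\varepsilon,\Lambda$, with the following property. Let $\mu$ be $(1+\varepsilon)\Delta$-separated and supported in $X$, and let $\lambda>0$ satisfy*
$$C_0W\le\sqrt\lambda\le a_{\min}/2 .$$
*Put $r_j=C_1\Delta W/|a_j|$ and $V_j=\bar B(x_j,r_j)$. Then $r_j\le\varepsilon\Delta/4$, (P) has a solution, and the following hold.*

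*(i) For every solution, $z$ is concentrated on $\bigcup_jV_j$ and $z(V_j)=1$ for each $j$. In particular $z(X)=k$. Moreover $|b-a_j|\le C_1W$ holds $z$-almost everywhere on $V_j$.*

*(ii) If $X=\mathbb T^d$, or if $X\subset\mathbb R^d$ is convex, the solution is unique. The measure $\nu$ has exactly $k$ atoms and is the unique global minimizer of (LS).*

*(iii) Let $(\nu,z)$ be feasible, and let $r>0$ satisfy $\max_jr_j\le r\le\varepsilon\Delta/4$. Set $\Gamma=C_1(\Delta/r)^2(J(\nu,z)-\min J)/\lambda$. Then*
$$z\Big(X\setminus\bigcup_j\bar B(x_j,r)\Big)\le\Gamma\qquad\text{and}\qquad z(\bar B(x_j,r))\ge1-\Gamma\ \text{ for all }j .$$

**Remark.** In case (ii), $\nu$ minimizes $\|\Phi\nu-y\|$ among all $\Delta$-separated measures on $X$ with at most $k$ atoms. So $\nu$ does not depend on $\lambda$ in the stated range, and it has no shrinkage bias. Under white Gaussian noise it is the maximum likelihood estimator for this class, although the program is not given $k$.

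### 3.2 Proof of Theorem 2

**Intuition on proof.** We use a primal-dual witness, in the spirit of [W09]. We first solve a problem restricted to neighbourhoods of the sources. A weighted energy estimate then bounds its error at each source separately. Finally, averages of the packing constraints certify that this solution also solves (P).

Rescale so that $\Delta=1$. The constants $c,C$ depend only on $d,\tau,\varepsilon,\Lambda$. Since $\psi$ is $C^2$ and $\psi(x)\le1-c|x|^2$ near $0$, we can fix $\rho\in(0,\varepsilon/4]$ such that
$$\psi\ge\tfrac12\quad\text{and}\quad\nabla^2(\psi^2)\preceq-c\,\mathrm{Id}\qquad\text{on }\bar B(0,\rho).$$
Let $U_j=\bar B(x_j,\rho)$. On $U_j$ we have $\psi_i=0$ for $i\ne j$. Write
$$A\nu=\Phi^*\Phi\nu-\psi*\nu,\qquad F(\nu)=Q(\nu)-2\operatorname{Re}\langle\Phi^*y,\nu\rangle+\|y\|^2 .$$
Then $Q(\nu)=\langle A\nu,\nu\rangle$, and $F$ is the sum of the first two terms of $J$.

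**The restricted problem.** Let $(\nu_j)$ minimize
$$F\Big(\sum_j\nu_j\Big)+\sum_j|\nu_j|(X)^2$$
over complex measures $\nu_j$ on $X\cap U_j$. A minimizer exists, because the functional is coercive by (C) and weak\* lower semicontinuous on bounded sets. Put
$$\nu^\star=\sum_j\nu_j,\qquad t_j=|\nu_j|(X),\qquad \eta=\Phi^*y-A\nu^\star .$$
For every $\nu$,
$$F(\nu)=F(\nu^\star)-2\operatorname{Re}\langle\eta,\nu-\nu^\star\rangle+Q(\nu-\nu^\star).\tag{4}$$
Adding a small Dirac mass to $\nu_j$, or rescaling $\nu_j$, gives the optimality conditions
$$|\eta|\le t_j\ \text{ on }X\cap U_j,\qquad \operatorname{Re}\langle\eta,\nu_j\rangle=t_j^2 .\tag{5}$$
Set $\sigma_j=\nu_j-a_j\delta_{x_j}$ and
$$e:=\eta-\psi*\mu=\Phi^*w-\sum_iA\sigma_i .\tag{6}$$
Write $\nu_j=\theta|\nu_j|$ with $|\theta|=1$, let $s_j=a_j/|a_j|$, and define
$$D_j=(t_j-|a_j|)^2+|a_j|\int\big(1-\psi_j\operatorname{Re}(\bar s_j\theta)\big)\,d|\nu_j| .$$

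**Lemma 2.** *We have $D_j\le\operatorname{Re}\langle e,\sigma_j\rangle$. If $f$ is $1$-Lipschitz and bounded by $1$ on $U_j$, then $|\langle f,\sigma_j\rangle|\le C\sqrt{D_j}$.*

*Proof.* Since $x_j\in X$, (5) gives $\operatorname{Re}\langle\eta,\sigma_j\rangle\ge t_j^2-t_j|a_j|$. Also
$$\operatorname{Re}\langle\psi*\mu,\sigma_j\rangle=|a_j|\int\psi_j\operatorname{Re}(\bar s_j\theta)\,d|\nu_j|-|a_j|^2 .$$
Subtracting proves the first claim.

For the second, we have
$$|\langle f,\sigma_j\rangle|\le\big|t_j-|a_j|\big|+I,\qquad I=\int\big(|x-x_j|+|\theta-s_j|\big)\,d|\nu_j| .$$
On $U_j$,
$$1-\psi_j\operatorname{Re}(\bar s_j\theta)=1-\psi_j+\tfrac12\psi_j|\theta-s_j|^2\ge c\big(|x-x_j|+|\theta-s_j|\big)^2 .$$
By Cauchy–Schwarz, $I^2\le Ct_jD_j/|a_j|$. This suffices if $t_j\le2|a_j|$. Otherwise $I\le3t_j\le6(t_j-|a_j|)\le6\sqrt{D_j}$. ∎

**Lemma 3.** *We have $\big|t_j-|a_j|\big|\le CW$ for all $j$. Moreover $|\partial^\alpha e|\le CW$ within distance $1$ of $X$, for $|\alpha|\le2$.*

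*Proof.* The operator $A$ has kernel $K(x,x')-\psi(x-x')$. By (D) and Lemmas 1 and 2,
$$|\partial^\alpha A\sigma_i(x)|\le C(1+|x-x_i|)^{-d-1}\sqrt{D_i},\qquad|\alpha|\le2 .\tag{7}$$
Let $A_{ij}=\operatorname{Re}\langle A\sigma_i,\sigma_j\rangle$ and $m_{ij}=(1+|x_i-x_j|)^{-d-1}$. The matrix $(A_{ij})$ is symmetric, and it is positive semidefinite by (C). Lemma 2, (6) and (7) give
$$|A_{ij}|\le Cm_{ij}\sqrt{D_iD_j},\qquad D_j\le CW\sqrt{D_j}-\sum_iA_{ij}.\tag{8}$$

Fix an index $l$ and a number $L\ge1$, and let $v_j=(1+|x_j-x_l|/L)^{-(d+1)/2}$. Appendix A shows that
$$\sum_jv_j^2\le CL^d,\qquad\sum_jm_{ij}(v_i-v_j)^2\le\frac CL\,v_i^2 .\tag{9}$$
As in the IMS localization formula [CFKS87], symmetry gives
$$\sum_{i,j}v_j^2A_{ij}=\sum_{i,j}v_iv_jA_{ij}+\frac12\sum_{i,j}(v_i-v_j)^2A_{ij}.$$
The first sum on the right is nonnegative. Let $E=\sum_jv_j^2D_j$. By (8), (9) and $2\sqrt{D_iD_j}\le D_i+D_j$, the second is at least $-CE/L$.

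Now multiply the second inequality in (8) by $v_j^2$ and sum over $j$. We obtain
$$E\le CWL^{d/2}\sqrt E+CE/L .$$
Choosing $L=\max(1,2C)$ yields $D_l\le E\le CW^2$, for every $l$. This proves the first claim. The second follows from (6) and (7), since $\sum_i(1+|x-x_i|)^{-d-1}\le C$ by separation. ∎

**The dual certificate.** We choose $C_1$ large, and then $C_0$ large in terms of $C_1$. Since $W\le a_{\min}/(2C_0)$, we may assume
$$r_j\le\rho,\qquad\tfrac34|a_j|\le t_j\le2|a_j|,\qquad\text{and hence}\quad t_j^2-\lambda\ge\lambda .$$
Let $z^\star=\sum_j|\nu_j|/t_j$. It is a packing, because the sets $U_j$ are more than $1$ apart. By (5), $\eta=t_j\theta$ holds $|\nu_j|$-almost everywhere, so $\nu^\star=\eta z^\star$.

Let $\pi_j$ be the probability measure obtained from $u(t)\,dt$ by moving the mass of $\{|t|\ge\frac12-r_j\}$ to the origin. This mass is at most $Cr_j^2$, since $u$ is Lipschitz and vanishes on $\partial B$. Define $\chi_j=(\pi_j*\mathbf 1_B)(\cdot-x_j)$. Directly from the definition:

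- $0\le\chi_j\le\mathbf 1_{B(x_j,1)}$, and $\chi_j=1$ on $V_j$;
- $\int\chi_j\,dz\le1$ for every packing $z$;
- $\chi_j\ge\psi_j$ on $U_j$, and $\chi_j\ge\psi_j-Cr_j^2\,\mathbf 1_{B(x_j,1)}$ everywhere.

The certificate is
$$S=\sum_j(t_j^2-\lambda)\chi_j-|\eta|^2+\lambda .$$

**Lemma 4.** *On $X\cap V_j$ we have $S=t_j^2-|\eta|^2\ge0$. On $X\setminus\bigcup_jV_j$ we have $S\ge\lambda q/2$.*

*Proof.* The first claim follows from (5).

Next let $x\in U_j\setminus V_j$, so that $\ell=|x-x_j|>r_j$. Here $q=1-\psi_j(x)$ lies in $[c\ell^2,\frac12]$. By Lemma 3, for $C_1$ large,
$$|\eta(x)-\psi_j(x)\eta(x_j)|=|e(x)-\psi_j(x)e(x_j)|\le CW\ell\le\frac{C}{C_1}|a_j|\ell^2\le\frac{t_jq}4 .$$
Since $|\eta(x_j)|\le t_j$, we get $|\eta(x)|^2\le t_j^2(1-3q/4)^2\le t_j^2(1-q)$. Together with $\chi_j(x)\ge1-q$, this gives $S(x)\ge\lambda q$.

Finally let $x\in X\setminus\bigcup_jU_j$, where $q\ge c$ by Lemma 1. By Lemma 3, $\eta=\sum_jt_js_j\psi_j+e'$ with $|e'|\le CW$. The weights $\psi_j$ and $q$ sum to one, so Jensen's inequality gives
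$$|\eta|^2\le\sum_jt_j^2\psi_j+|e'|^2/q .$$
At most $C$ sources lie within distance $1$ of $x$, and $t_jr_j\le2C_1W$. Therefore
$$S\ge\lambda q-C(1+C_1^2)W^2 .$$
For $C_0$ large, this is at least $\lambda q/2$. ∎

**End of the proof.** Let $(\nu,z)$ be feasible. Using (4) and completing the square,
$$J(\nu,z)-J(\nu^\star,z^\star)=Q(\nu-\nu^\star)+\int|b-\eta|^2dz+\int(|\eta|^2-\lambda)\,d(z^\star-z).$$
Since $\int(|\eta|^2-\lambda)\,dz^\star=\sum_j(t_j^2-\lambda)$, the right side equals
$$Q(\nu-\nu^\star)+\int|b-\eta|^2dz+\int S\,dz+\sum_j(t_j^2-\lambda)\Big(1-\int\chi_j\,dz\Big).\tag{10}$$
All terms are nonnegative. So $(\nu^\star,z^\star)$ is a solution, and all terms vanish at every solution.

(i) By Lemma 4, $z$ is concentrated on $\bigcup_jV_j$. Then $z(V_j)=\int\chi_j\,dz=1$. Also $b=\eta$ holds $z$-almost everywhere. On $V_j$,
$$|\eta-a_j|\le C|a_j|r_j^2+CW=(CC_1r_j+C)W\le C_1W,$$
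provided $C_1\ge2C$ and $C_0$ is large.

(ii) On $U_j$ we have $\eta=a_j\psi_j+e$. Hence
$$\nabla^2|\eta|^2\preceq\big(-c|a_j|^2+C|a_j|W+CW^2\big)\mathrm{Id}\prec0 .$$
So $|\eta|$ has only one maximizer on the convex set $X\cap U_j$. By (5), $S$ has at most one zero in $X\cap V_j$. By (i) it has exactly one, say $y_j$, and every solution equals $(\sum\eta(y_j)\delta_{y_j},\sum\delta_{y_j})$. The points $y_j$ are $1$-separated. Since (P) is a relaxation of (LS), this measure is the unique minimizer of (LS).

(iii) Let $H=J(\nu,z)-\min J$, and let $O$ be the complement in $X$ of the balls $\bar B(x_j,r)$. On $O$ we have $S\ge c\lambda r^2$, so (10) gives $z(O)\le CH/(\lambda r^2)$. It also gives $\int\chi_j\,dz\ge1-H/\lambda$. Since $\chi_j$ vanishes on the other balls, $z(\bar B(x_j,r))\ge1-H/\lambda-z(O)$. ∎

## 4 Sparsistency for the discretized P-Lasso

### 4.1 The finite program

Let $X$ be a finite subset of $h\mathbb Z^d$, with $1/h$ an integer on the torus. The sources need not lie on the grid. We only assume that each is within distance $\sqrt d\,h$ of $X$. With the conventions $0/0=0$ and $t/0=\infty$ for $t>0$, consider
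$$\begin{gathered}\min_{\nu\in\mathbb C^X,\ z\in\mathbb R_+^X}\ \Big\|\sum_x\nu_x\phi(x)-y\Big\|^2-\sum_{x,x'}\psi(x-x')\bar\nu_x\nu_{x'}+\sum_x\Big(\frac{|\nu_x|^2}{z_x}+\lambda z_x\Big)\\ \text{subject to}\quad z\big(B(x,\Delta/2+\sqrt d\,h)\big)\le1\quad\text{for all }x\in h\mathbb Z^d .\end{gathered}\tag{P$_h$}$$
Only finitely many constraints are non-trivial. Under (C) this is a second-order cone program, which interior point methods solve to any accuracy in polynomial time [NN94]. Here and below, $d$ is fixed, and time counts arithmetic operations and kernel evaluations.

### 4.2 Sparsistency result

**Theorem 3.** *Let $\tau\in(0,1/8]$ and $\varepsilon\in(0,1]$, and assume (C) and (D). Let $\mu$ be $(1+\varepsilon)\Delta$-separated, with arbitrary shifts from the grid. After enlarging $C_0$ and $C_1$, statements (i) and (iii) of Theorem 2 hold for (P$_h$), with $W$ replaced in both hypothesis and conclusions by*
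$$W_h=W+a_{\max}h/\Delta .$$
*In particular, every solution of (P$_h$) satisfies $\sum_xz_x=k$.*

*Proof.* Take $\Delta=1$. The hypothesis forces $h\le1/(2C_0)$. Move each source to a nearest point of $X$. For $C_0$ large, the resulting measure $\mu'$ is $(1+\varepsilon/2)$-separated. We have $y=\Phi\mu'+w'$ with $w'=w+\Phi(\mu-\mu')$. By (D) and separation, $w'$ has noise level at most $CW_h$. So Theorem 2, with $\varepsilon/2$ in place of $\varepsilon$, applies to $\mu'$ and to (P) on $X$.

Every ball of radius $\frac12$ lies in one of the balls used in (P$_h$). Hence the feasible set of (P$_h$) is contained in that of (P). Conversely, a solution of (P) puts unit mass on each of $k$ balls that are at least $1+\varepsilon/4\ge1+2\sqrt d\,h$ apart. It is therefore feasible for (P$_h$). So the two programs have the same value and the same solutions.

It remains to recentre the balls at the true sources. Since $h\le W_h/|a_j|$, we can take the new $r_j$ to be at least twice the old radius and at least $2\sqrt d\,h$. This gives (i). For (iii), apply the statement for $\mu'$ with radius $r/2$. ∎

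**Remark (reading off the sources).** A source may be shared between neighbouring grid points, but its total weight in $z$ is exactly one. The grid step only needs to be a small multiple of $\Delta\,a_{\min}/a_{\max}$, whatever $k$ is.

An approximate solution suffices. Suppose that (iii) holds with $r\le\Delta/12$ and $\Gamma<\frac12$, and select the points $x\in X$ with $z(\bar B(x,2r))>\frac12$. Each selected point is within $3r$ of a source, and each ball $\bar B(x_j,r)$ contains a selected point. Grouping selected points at distance at most $\Delta/2$ thus gives exactly $k$ groups, and locates each source to within $3r$.

## 5 Translation invariant kernel

### 5.1 Recovery at the Rayleigh limit

Suppose that $K(x,x')=\kappa(x-x')$ with $\kappa$ integrable. Then $Q(\nu)=\int(\hat\kappa-\hat\psi)|\hat\nu|^2$, with a sum over $\mathbb Z^d$ on the torus. Since $\hat\kappa\ge0$, Lemma 1 shows that (C) holds as soon as
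$$\hat\kappa(\xi)\ge|B|\qquad\text{for }|\xi|<(\gamma_d+\tau)/\Delta .\tag{11}$$

Call a positive definite function $\kappa_1\in C^4(\mathbb R^d)$ *admissible* if $\hat\kappa_1>0$ on the open unit ball and its derivatives of order $0$ to $4$ are $O((1+|x|)^{-d-1})$.

**Theorem 4.**

*(a) Let $X=\mathbb T^d$, $f_c\ge2\gamma_d$, $\Delta=\gamma_d/f_c$, $\tau=\lambda=0$ and $\Phi\nu=|B|^{1/2}(\hat\nu(\xi))_{\xi\in\mathbb Z^d,\,|\xi|<f_c}$. Then (P) is convex. From noiseless data, it recovers every finite sum of complex Dirac masses whose sources are more than $\gamma_d/f_c$ apart.*

*(b) Let $\kappa_1$ be admissible and let $\gamma>\gamma_d$. There are $M,\tau,\varepsilon,\Lambda$, depending only on $d,\gamma,\kappa_1$, with the following property. For $\kappa=M\kappa_1(f_c\,\cdot)$ and $\Delta=(\gamma_d+2\tau)/f_c$, Theorems 2 and 3 apply to $\gamma/f_c$-separated measures. This holds on $\mathbb R^d$ for all $f_c>0$, and on $\mathbb T^d$, with $\kappa$ periodized, for all $f_c\ge2\gamma$.*

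*Proof.* Part (a) follows from (11) and Theorem 1.

For (b), take $\tau=\min(\frac18,\frac{\gamma-\gamma_d}3)$ and $\varepsilon=\tau/(\gamma_d+2\tau)$. Then
$$(1+\varepsilon)\Delta\le\gamma/f_c,\qquad(\gamma_d+\tau)/\Delta=(1-\varepsilon)f_c .$$
We have $\hat\kappa(\xi)=Mf_c^{-d}\hat\kappa_1(\xi/f_c)$, and $\hat\kappa_1$ has a positive minimum on $\bar B(0,1-\varepsilon)$. Since $|B|$ is a fixed multiple of $f_c^{-d}$, (11) holds for $M$ large. Condition (D) follows from the decay of $\kappa_1$, which periodization preserves up to a constant. ∎

The factor $M$ only rescales the data. Three cases deserve mention.

- **Fourier samples.** Take $\hat\kappa_1$ to be a smooth bump supported in the closed unit ball, which amounts to weighting the samples. Unweighted samples on the torus are also covered by Theorems 2 and 3, with $\Lambda$ depending on $f_c$.
- **The circle.** For the frequencies $-m,\dots,m$, part (a) applies with $f_c=m+1$. So any separation above $1/(m+1)$ suffices. This is sharp for each $m$, since all translates of $m+1$ equispaced unit spikes have the same data.
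- **Gaussian blur.** Every Gaussian is admissible. So signed sources are recovered at any prescribed separation, with constants depending on the ratio of the separation to the width.

### 5.2 Airy deconvolution

Take $G=\mathbb R^d$ and $f_c=1$. The Airy pattern is the probability density $p=|\widehat{\mathbf 1_D}|^2/|D|$, where $D=B(0,\frac12)$. Its Fourier transform is positive on the open unit ball and zero outside. By the asymptotics of Bessel functions, $p$ and each of its derivatives are $O((1+|x|)^{-d-1})$. Hence $\kappa_1=p*p$ is admissible.

In the model of [CM21], $\mu$ is a probability measure and one observes $N$ independent photons $Z_i$ with density $p*\mu$. We assume known bounds $0<a_-\le a_j\le a_+\le1$ and $x_j\in[-R,R]^d$, with $R\ge1$.

**Corollary 1.** *Let $\gamma>\gamma_d$ and $\zeta,\beta\in(0,1)$, and let $\mu$ be $\gamma$-separated. Suppose that*
$$N\ge C(d,\gamma)\,\frac{a_+}{\zeta^2a_-^2}\,\log\frac{2R}{\zeta a_-\beta}.$$
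*Then, with probability at least $1-\beta$, one instance of (P$_h$) returns $k$ and every position to within $\zeta$. The running time is polynomial in $N$, $R$ and $1/(\zeta a_-)$.*

*Proof.* Let $P_N$ be the empirical measure of the photons, and let $\hat\Pi$ be the indicator of the unit ball. In $L^2(\mathbb R^d)$, set $\Phi\nu=\sqrt M\,p*\nu$ and $y=\sqrt M\,\Pi*P_N$. Since $p*\Pi=p$,
$$\Phi^*w(x)=\frac MN\sum_i\big(p(x-Z_i)-\mathbb E\,p(x-Z_i)\big).$$
By separation, $p*\mu\le Ca_+$. So the variables $\partial^\alpha p(x-Z_i)$, for $|\alpha|\le2$, are bounded and have variance at most $Ca_+$.

Let $W=c_1\zeta a_-$. Bernstein's inequality gives
$$\mathbb P\big(|\partial^\alpha\Phi^*w(x)|>W/2\big)\le2\exp(-cNW^2/a_+).$$
The derivatives of $\Phi^*w$ up to order three are bounded deterministically. A union bound over a net of $(CR/W)^d$ points thus shows that $W$ is a valid noise level with probability at least $1-\beta$.

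Take $h=c_1\zeta a_-/a_+$, $X=h\mathbb Z^d\cap[-R,R]^d$ and $\lambda=a_-^2/4$. Then $W_h\le Cc_1\zeta a_-$. Choose $r=c_2\zeta$ with $c_2$ small, and then choose $c_1$ small in terms of $c_2$. Theorem 3 and the remark after it now apply to any feasible point whose value is within $c\lambda r^2$ of the minimum. ∎

For comparable amplitudes, fixed $\zeta$ and $\beta$, and $R$ polynomial in $k$, this is $N=O(k\log k)$. That is also the order needed for every source to emit at least one photon.

## 6 Below the Rayleigh limit

Intervals tile the line, but balls do not tile $\mathbb R^d$ for $d\ge2$. We use the resulting slack to let the kernel be slightly wider than the separation. In this section $G=\mathbb R^d$, $d\ge2$ and $\Delta=1$. The constants $c,C$ depend only on $d$.

### 6.1 The iterated P-Lasso

For small $\varepsilon\in(0,1/8]$, let
$$\Psi=\frac{\psi^\circ+\varepsilon|B|\,u*u}{1+\varepsilon|B|\,\|u\|_2^2}.$$
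Then $\Psi(0)=1$. By (2), $\hat\Psi\le2|B|$ everywhere, and $\hat\Psi(\xi)\le0$ for $|\xi|\ge\gamma_d\sqrt{1+\varepsilon}$.

Fix a smooth function $\vartheta:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. In this section and in Appendix B we redefine $\psi$, and with it $\psi_j$, $q$ and $\mathcal D$, by
$$\psi(x)=\Psi(x)\,\vartheta\Big(\frac{1-|x|}\varepsilon\Big),\qquad T=\Psi-\psi .$$
Thus $\psi(x)=0$ for $|x|\ge1-\varepsilon$. The identity (3) is purely algebraic and remains valid. The next lemma is proved in Appendix B.

**Lemma 5.** *For $\varepsilon$ small enough, $\|T\|_{C^2}\le C\varepsilon^{3/2}$, and every $(1-\varepsilon)$-separated set $\{x_j\}$ satisfies*
$$q\ge c\,\varepsilon\min(1,\ell)^2,\qquad\sum_j\psi_j(x)\,|x-x_j|\le C\min(1,\ell(x)).$$

The curvature in this lemma has order $\varepsilon$, while the tail $T$ has the smaller order $\varepsilon^{3/2}$. We can therefore evaluate the tail at the previous iterate. Start from $\nu^0=0$, and let $(\nu^{n+1},z^{n+1})$ minimize, up to an additive error $\iota^2$,
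$$J_n(\nu,z)=\|\Phi\nu-y\|^2-\langle\Psi*\nu,\nu\rangle+2\operatorname{Re}\langle T*\nu^n,\nu\rangle+\int\Big|\frac{d\nu}{dz}\Big|^2dz .$$
The minimum is over $\nu=bz$ and positive measures $z$ on $X$ with $\psi*z\le1$ on $X$.

Errors are measured in a local bounded-Lipschitz norm. With $\|f\|_{C^1(U)}=\max_{|\alpha|\le1}\sup_U|\partial^\alpha f|$, set
$$\|f\|_Y^2=\sum_{m\in\mathbb Z^d}\|f\|^2_{C^1(m+[0,1]^d)},\qquad\|\sigma\|_*=\sup_{\|f\|_Y\le1}|\langle f,\sigma\rangle| .$$

**Theorem 5.** *For each $d\ge2$ there is $\varepsilon>0$ with the following property. Suppose that $\|\Phi\nu\|^2\ge4|B|\int_{|\xi|\le\gamma_d\sqrt{1+\varepsilon}}|\hat\nu|^2$ for all $\nu$. Then each $J_n$ is convex. For every $(1-\varepsilon)$-separated complex measure $\mu$ on $X$ and every $w$,*
$$\|\nu^n-\mu\|_*\le2^{-n}\|\mu\|_*+C(\|w\|+\iota).$$
*The product of the separation and the cutoff frequency is*
$$\gamma_d^*:=\gamma_d\,(1-\varepsilon)\sqrt{1+\varepsilon}<\gamma_d .$$

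### 6.2 Proof of Theorem 5

**Step 1: every feasible pair satisfies $\|\nu-\mu\|_*^2\le C\,\mathcal D(\nu,z)/\varepsilon$.** Let $m_j=\int\psi_j\,dz$. Since $x_j\in X$, we have $m_j\le1$, so all terms in the second line of (3) are nonnegative. For a test function $f$,
$$\langle f,\nu-\mu\rangle=\int\Big(q\bar f+\sum_j\psi_j\big(\bar f-\bar f(x_j)\big)\Big)b\,dz+\sum_j\bar f(x_j)\Big(\int\psi_j(b-a_j)\,dz-a_j(1-m_j)\Big).$$
Let $f^\sharp(x)=\|f\|_{C^1(B(x,1))}$. By Lemma 5, the bracket in the first integral is bounded by $Cf^\sharp\sqrt{q/\varepsilon}$. Cauchy–Schwarz and (3) now give
$$|\langle f,\nu-\mu\rangle|\le C\sqrt{\mathcal D/\varepsilon}\,\Big(\int(f^\sharp)^2dz+\sum_jf^\sharp(x_j)^2\Big)^{1/2}.$$
We have $\psi\ge\frac12$ on a neighbourhood of $0$ that does not depend on $\varepsilon$. The constraint on $z$ therefore bounds its mass on each unit cube by $C$. Each cube also contains at most $C$ sources. So the last factor is at most $C\|f\|_Y$.

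**Step 2: $\|T*\sigma\|_Y\le C\varepsilon^{3/2}\|\sigma\|_*$.** In each cube $m+[0,1]^d$, choose a point $y_m$ and a multi-index $\alpha_m$ attaining the $C^1$ norm of $T*\sigma$. For a finitely supported sequence with $\sum|c_m|^2\le1$,
$$\sum_mc_m\,\partial^{\alpha_m}(T*\sigma)(y_m)=\int f\,d\sigma,\qquad f=\sum_mc_m(\partial^{\alpha_m}T)(y_m-\cdot).$$
Since $T$ is supported in the closed unit ball, each cube meets boundedly many of these supports, and each support meets boundedly many cubes. Hence $\|f\|_Y\le C\|T\|_{C^2}$. Taking the supremum over $(c_m)$ and using Lemma 5 proves the claim.

**Step 3: contraction.** The hypothesis gives $\langle\Psi*\nu,\nu\rangle\le\frac12\|\Phi\nu\|^2$, so $J_n$ is convex. The measure $z_0=\sum\delta_{x_j}$ is feasible, because $q\ge0$. Write $\sigma=\nu-\mu$ and $\sigma^n=\nu^n-\mu$. Expanding, and using $\langle\psi*\mu,\mu\rangle=\sum|a_j|^2$,
$$J_n(\nu,z)-J_n(\mu,z_0)=\|\Phi\sigma\|^2-\langle\Psi*\sigma,\sigma\rangle-2\operatorname{Re}\langle w,\Phi\sigma\rangle+\mathcal D(\nu,z)+2\operatorname{Re}\langle T*\sigma^n,\sigma\rangle .$$
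The first three terms sum to at least $-2\|w\|^2$. At the next iterate, the left side is at most $\iota^2$. By Steps 1 and 2,
$$c\,\varepsilon\|\sigma^{n+1}\|_*^2\le2\|w\|^2+\iota^2+C\varepsilon^{3/2}\|\sigma^n\|_*\|\sigma^{n+1}\|_* .$$
It follows that
$$\|\sigma^{n+1}\|_*\le C\varepsilon^{1/2}\|\sigma^n\|_*+C\varepsilon^{-1/2}(\|w\|+\iota).$$
Fix $\varepsilon$ with $C\varepsilon^{1/2}\le\frac12$ and iterate. ∎

**Corollary 2.** *In the photon model of Section 5.2 with $d\ge2$, let $\gamma>\gamma_d^*$ and let $\mu$ be $\gamma$-separated. Then $C(d,\gamma)/(\zeta a_-)^2$ photons suffice to find $k$ and every position to within $\zeta$, with probability $9/10$. The running time is polynomial in $R$ and $1/(\zeta a_-)$.*

*Proof.* Change the unit of length so that the separation exceeds $1-\varepsilon$ and the cutoff exceeds $\gamma_d\sqrt{1+\varepsilon}$. Define $\Phi$ and $y$ as in Corollary 1, with $M$ large enough for Theorem 5. Constants may now depend on $\gamma$, and we may assume $\zeta\le1/8$.

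By independence, $\mathbb E\|w\|^2\le C/N$. So $\|w\|\le C/\sqrt N$ with probability $9/10$. Rounding $\mu$ to a grid of small step $h$ keeps it $(1-\varepsilon)$-separated. It changes $\mu$ by $O(h)$ in $\|\cdot\|_*$, and $\Phi\mu$ by $O(h)$ in norm. Take $h$ and $\iota$ to be small multiples of $\zeta a_-$. After $n=O(\log\frac1{\zeta a_-})$ cone programs, we have $\|\nu^n-\mu\|_*\le c'\zeta a_-$, where $c'$ is any prescribed constant.

For each grid point $x$, let $f_x$ be a bump with values in $[0,1]$, equal to $1$ on $B(x,\zeta/2)$, supported in $B(x,\zeta)$, and with $\|f_x\|_Y\le C/\zeta$. For $c'$ small, $|\langle f_x,\nu^n-\mu\rangle|<a_-/2$. So the grid points with $|\langle f_x,\nu^n\rangle|>a_-/2$ form exactly $k$ well-separated groups, one within $\zeta$ of each source. ∎

## 7 Comparison with lower bounds and other methods

Let $\lambda_1(L)$ be the length of a shortest non-zero vector of a lattice $L\subset\mathbb R^d$, and let $L^*$ be the dual lattice. Set $\underline\gamma_d=\sup_L\lambda_1(L)\lambda_1(L^*)$. The following is a periodic form of the lattice obstruction of [M15, CM21].

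**Proposition 1.** *Let $\gamma<\underline\gamma_d$. For all large $f_c$, there are two $\gamma/f_c$-separated probability measures on $\mathbb T^d$ that have different numbers of atoms and the same Fourier coefficients for $|\xi|\le f_c$.*

*Proof.* Choose a lattice $L$ with $\lambda_1(L)>\gamma$ and $\lambda_1(L^*)>1$, and write $L^*=P\mathbb Z^d$. Round the entries of $f_cP$ to obtain an integer matrix $P'$. The uniform probability measure on $(P')^{-\top}\mathbb Z^d/\mathbb Z^d$ has $|\det P'|$ atoms, and its spectrum is $P'\mathbb Z^d$. By continuity of $\lambda_1$, for large $f_c$ it is $\gamma/f_c$-separated, and its Fourier coefficients vanish for $0<|\xi|\le f_c$. Repeating the construction with $(1+t)P$, for a small fixed $t>0$, gives the second measure. ∎

We have $\underline\gamma_1=1$, and the hexagonal lattice gives $\underline\gamma_2\ge2/\sqrt3$. The Conway–Thompson theorem [MH73] provides self-dual lattices with $\lambda_1^2\ge(1+o(1))\,d/(2\pi e)$, while $\gamma_d\sim d/(2\pi)$. So the separation in Theorem 4 is optimal for $d=1$, within $5.7\%$ of optimal for $d=2$, and within a factor $e+o(1)$ as $d\to\infty$.

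| Separation $\times\,f_c$ | $d=1$ | $d=2$ |
|---|---|---|
| BLASSO [F16, VDHP18] | 1.26 | 1.68 (square of frequencies) |
| Matrix pencil and tensor methods [M15, CM21] | 1 | 1.53 |
| P-Lasso (Theorem 4) | 1 | $\gamma_2\approx1.2197$ |
| Iterated P-Lasso (Theorem 5) | not applicable | $\gamma_2^*<\gamma_2$ |
| Lower bound for any method [M15, CM21] | 1 | $2/\sqrt3\approx1.1547$ |

Compared with the SR-Lasso guarantee in [PP23], Theorem 3 holds in every dimension, for every shift, and down to the Rayleigh distance. In exchange, the P-Lasso needs a lower bound on the separation as input, and its grid must be fine relative to the dynamic range.

## Conclusion

Above the Rayleigh distance, least squares over separated spikes has a convex relaxation that remains exact under noise of size comparable to the smallest amplitude. The relaxation counts the sources exactly, both in the continuum and on a fixed grid. In the plane, the critical constant for resolving Airy disks is at least $2/\sqrt3$ by [CM21], and it is strictly smaller than Rayleigh's constant, even for polynomial-time methods. Its exact value remains open.

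## A Supplementary bounds for the proof of Theorem 2

We prove (9). By separation, a ball of radius $r\ge\frac12$ contains at most $Cr^d$ sources. Summing over dyadic shells gives $\sum_jv_j^2\le CL^d$. It also gives, for $R\ge1$,
$$\sum_{j:\,|x_j-x_i|\le R/2}m_{ij}|x_i-x_j|^2\le CR,\qquad\sum_{j:\,|x_j-x_i|>R/2}m_{ij}\le C/R .$$
Take $R=L+|x_i-x_l|$, so that $v_i^2=(L/R)^{d+1}$.

If $|x_j-x_i|\le R/2$, the mean value theorem gives $|v_i-v_j|\le Cv_i|x_i-x_j|/R$. These indices contribute at most $Cv_i^2/R$.

For the other indices, use $(v_i-v_j)^2\le v_i^2+v_j^2$ and $m_{ij}\le CR^{-d-1}$. They contribute at most
$$Cv_i^2/R+CR^{-d-1}L^d=Cv_i^2/R+Cv_i^2/L .$$
Since $R\ge L$, (9) follows. ∎

## B Proof of Lemma 5

**Behaviour at the edge.** Let $|x|=1-t$ with $0\le t\le1$. The lens $B\cap(B+x)$ has volume at most $Ct^{(d+1)/2}$. It lies within distance $t$ of $\partial B$, where $|\partial^\alpha u|\le Ct^{2-|\alpha|}$ for $|\alpha|\le2$. Since $u\le C\mathbf 1_B$ and $d\ge2$,
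$$|\partial^\alpha\Psi(x)|\le Ct^{7/2-|\alpha|},\qquad|\alpha|\le2 .$$
The tail $T$ is supported where $t\le2\varepsilon$, so the Leibniz rule gives $\|T\|_{C^2}\le C\varepsilon^{3/2}$. Moreover
$$\psi(x)\le C(1-\varepsilon-|x|)_+^{7/2}.\tag{12}$$
For $t\ge2\varepsilon$, this holds because $t\le2(t-\varepsilon)$. For $\varepsilon\le t\le2\varepsilon$, it holds because $\vartheta$ is flat at $1$, so that $\vartheta(t/\varepsilon)\le C(t/\varepsilon-1)^{7/2}$.

Every source other than one nearest to $x$ is at distance at least $1-\varepsilon-\ell(x)$ from $x$. At most $C$ of them have $\psi_j(x)\ne0$. By (12), they contribute at most $C\ell(x)^{7/2}$ to $\sum_j\psi_j(x)$. This proves the bound on $\sum_j\psi_j(x)|x-x_j|$ when $\ell(x)\le1$. For $\ell(x)>1$ the sum is zero.

**Behaviour near a source.** By (1), the second radial derivative of $u$ at $\partial B$, taken from inside, is positive. So $u(t)\ge c(\frac12-|t|)^2$ on $B$.

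For small $x\ne0$, consider the points $t$ that make an angle of at most $\pi/3$ with $-x$ and satisfy
$$\tfrac12-\tfrac{|x|}2\le|t|\le\tfrac12-\tfrac{|x|}4 .$$
They satisfy $|t-x|\ge|t|+|x|/2\ge\frac12$, and they fill a volume of at least $c|x|$. Hence
$$1-\psi^\circ(x)=\int_{B\setminus(B+x)}u\ge c|x|^3 .$$
The Hessian of the even function $u*u$ at $0$ is $-\int\nabla u\,\nabla u^\top\prec0$. Therefore $1-\Psi(x)\ge c|x|^3+c\,\varepsilon|x|^2$ for small $x$. Accounting for the other sources,
$$q\ge c\,\ell^3+c\,\varepsilon\ell^2-C\ell^{7/2}\ge c\,\varepsilon\ell^2\qquad\text{when }\ell\le\ell_0,$$
where $\ell_0>0$ depends only on $d$.

**Behaviour far from the sources.** We claim that $q\ge c$ when $\ell\ge\ell_0$ and $\varepsilon$ is small. Suppose not. After translation, there are $\varepsilon_n\to0$ and $(1-\varepsilon_n)$-separated sets with $\ell(0)\ge\ell_0$ and $q(0)\le1/n$. Only the boundedly many sources in the unit ball matter, and $\psi\le\Psi\to\psi^\circ$ uniformly. A subsequence therefore yields a finite $1$-separated set with $|x_j|\ge\ell_0$ and $\sum_j\psi^\circ(x_j)\ge1$.

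The open balls $B+x_j$ are disjoint and $u>0$ on $B$, so their closures cover $B$. These closures meet each other in finitely many points. Since $d\ge2$, removing those points leaves $B$ connected. Hence a single closed ball $\bar B+x_j$ contains $B$. This forces $x_j=0$, a contradiction. ∎
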